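\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notns}[thm]{Notations}

\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{The Singular Set in the Non-Convex Fully Nonlinear Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Obstacle problem, fully nonlinear equations, singular set, uniqueness of blow-ups}
\subjclass[2020]{Primary: 35R35. Secondary: 35J60, 35B65.}

\begin{document}

\begin{abstract}
We consider the obstacle problem
\[
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0,
\]
for an arbitrary uniformly elliptic operator $F$ of class $C^1$. We prove that if a solution is close to a quadratic solution at one scale, then every nearby free boundary point is regular or has a unique quadratic blow-up, and the free boundary has finite area. It follows that the stratification of the singular set, proved by Savin and Yu for convex $F$, holds in every dimension without convexity. For concave $F$ this covers all points where the contact set has density zero. If $F$ is also rotation invariant, the whole free boundary has locally finite area, and the classical theory holds outside a closed set of dimension less than $n-1$.

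The proof rests on an inequality of Monneau type and on a Liouville theorem in which a positive Jacobi field takes the place of convexity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^n$ be open, $n\ge2$. We consider the fully nonlinear obstacle problem
\begin{equation}\label{problem}
\begin{cases}
F(D^2u)=\chi_{\{u>0\}},\\
u\ge0,
\end{cases}
\qquad\text{in }\Omega .
\end{equation}
A \emph{solution} is a continuous function $u\ge0$ that satisfies $F(D^2u)\le1$ in $\Omega$ and $F(D^2u)=1$ in $\{u>0\}$ in the viscosity sense. Its free boundary is $\Gamma=\Omega\cap\partial\{u>0\}$.

For the Laplacian, Caffarelli \cite{C77,C98} showed that the blow-up at a free boundary point is either a half-space solution or a quadratic polynomial. Near points of the first kind $\Gamma$ is smooth, and points of the second kind lie on $C^1$ manifolds. The latter result was reproved and refined with monotonicity formulas in \cite{M,CSV,FSe}. For convex $F$, the alternative is due to Lee \cite{L}; see also \cite{FSh}. Savin and Yu \cite{SY,SY2} treated the singular set for convex $F\in C^{1,\alpha}$. They proved that its top stratum lies on $C^{1,\alpha}$ hypersurfaces and its lower strata on $C^{1,\log^\beta}$ manifolds.

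Convexity of $F$ makes the pure second derivatives of $u$ supersolutions of the linearized equation. This is why entire solutions are convex, and it drives the iteration in \cite{SY}. Without convexity, even for concave $F$, this mechanism is lost. Zahl \cite{Z} recently showed that flat free boundaries are smooth for smooth non-convex $F$; see also \cite{RT} for $C^{1,\alpha}$ regularity. He raised the structure of the singular set in the non-convex case as an open problem. We answer this question for the singular set in the classical sense, that is, for the points with a quadratic blow-up. Our hypotheses are the following.

\begin{enumerate}
\item[(H1)] $F\in C^1(\mathcal S)$ and $F(0)=0$, where $\mathcal S$ denotes the symmetric $n\times n$ matrices.
\item[(H2)] There are $0<\lambda\le\Lambda$ with $\lambda I\le DF(M)\le\Lambda I$ for all $M\in\mathcal S$.
\end{enumerate}

They are in force throughout the paper. Set
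\[
\KK=\{P\in\mathcal S: P\ge0,\ F(P)=1\},\qquad p_P(x)=\tfrac12Px\cdot x .
\]
A \emph{blow-up} of $u$ at $x_0\in\Gamma$ is a locally uniform limit of $u_{x_0,r}(x)=r^{-2}u(x_0+rx)$ along a sequence $r\to0$. We call $x_0$ \emph{regular} if some blow-up is a half-space solution $\frac12(\xi\cdot x)_+^2$ with $F(\xi\otimes\xi)=1$. We call it \emph{singular} if some blow-up is $p_P$ with $P\in\KK$. We write $\Sigma$ for the set of singular points, and $\EE$ for the set of free boundary points that are neither regular nor singular.

Our main result is the counterpart of the flatness theorem at the other end of Caffarelli's alternative.

\begin{thm}\label{ThmA}
There are $\eps,\beta,C>0$, depending only on $n$ and $F$, with the following property. Let $u$ be a solution in $B_1$ with $|u-p_P|\le\eps$ in $B_1$ for some $P\in\KK$.
\begin{enumerate}
\item Every point of $\Gamma\cap B_{1/2}$ is regular or singular, and $\HH^{n-1}(\Gamma\cap B_{1/2})\le C$.
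\item For every $x_0\in\Sigma\cap B_{1/2}$ there is $P_{x_0}\in\KK$ such that
\[
|u(x_0+x)-p_{P_{x_0}}(x)|\le C|x|^2\big|\log|x|\big|^{-\beta}\qquad\text{for }0<|x|\le\tfrac12 .
\]
If $P_{x_0}$ has rank one, the right-hand side can be replaced by $C|x|^{2+\beta}$.
\end{enumerate}
\end{thm}

This gives the following structure theorem for arbitrary solutions.

\begin{thm}\label{ThmB}
Let $u$ be a solution in $\Omega$.
\begin{enumerate}
\item The blow-up $p_{P_{x_0}}$ at each $x_0\in\Sigma$ is unique. If $\dim\ker P_{x_0}=d$, then near $x_0$ the set $\Sigma$ lies in a $d$-dimensional manifold of class $C^{1,\log^\beta}$. The stratum $d=n-1$ lies locally in a $C^{1,\beta}$ hypersurface.
\item The set $\EE$ is closed in $\Omega$ and meets every $C^1$ hypersurface in an $\HH^{n-1}$-null set. In $\Omega\setminus\EE$ the free boundary has locally finite $\HH^{n-1}$ measure.
\end{enumerate}
\end{thm}

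For concave operators we can say more about $\EE$.

\begin{thm}\label{ThmC}
Let $F$ be concave and let $u$ be a solution in $B_1$. The following hold with positive constants depending only on $n$ and $F$.
\begin{enumerate}
\item If $x_0\in\EE$ and $B_r(x_0)\subset B_1$, then $|\{u=0\}\cap B_r(x_0)|\ge cr^n$. Hence $\Sigma$ is exactly the set of free boundary points at which $\{u=0\}$ has lower density zero.
\item If $F(M)$ depends only on the eigenvalues of $M$, then
\[
\HH^{n-1}(\Gamma\cap B_{1/2})\le C\qquad\text{and}\qquad\HH^{n-1-\beta}(\EE)=0 .
\]
\end{enumerate}
\end{thm}

The proof of Theorem \ref{ThmA} has two main ingredients.

The first is a substitute for Monneau's monotonicity formula \cite{M}. At each scale $r$ we solve the unconstrained equation in $B_r$ with boundary data $u$, and we follow the Hessian $A_r$ of this solution at the origin. A first linearization identifies the direction of $A_r-P$. A second and much finer one expresses the increment of $A_r$ through a nonnegative measure carried by the limit of the contact sets. Positivity of this measure shows that the increments are summable and that, to leading order, they do not move $A_r$ away from $P$. Unconstrained replacements and the linearization to the thin obstacle problem are used in \cite{SY}. The idea of following a quadratic part across scales appears, for the Laplacian, in \cite{ALS}.

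The second ingredient describes how a solution can leave the neighborhood of $p_P$. By the first ingredient, at that scale it resembles an entire solution that differs from $p_P$ by $O(|x|^{2-\alpha})$. We have no way to show that this solution is convex. We show instead that, unless it is a polynomial, a translation or a dilation generates a positive solution of the linearized equation, and that this forces the free boundary to be regular. This is in the spirit of the theorem of Hardt and Simon \cite{HS} on minimal hypersurfaces. For the structure of entire solutions when $F$ is linear or convex, see \cite{EFW,CL,BDJK}.

Two examples explain the form of the statements. First, $\EE$ cannot be omitted from Theorem \ref{ThmB}. By \cite{NV}, there is a non-polynomial $2$-homogeneous solution $w$ of a smooth uniformly elliptic equation $F_0(D^2w)=0$ in $\RR^{12}$. For large $K$, the function $w+K|x|^2$ solves \eqref{problem} with $F(M)=1+F_0(M-2KI)/|F_0(-2KI)|$, and $\EE=\{0\}$. Second, Theorem \ref{ThmA} is false if $F$ is only Lipschitz. By \cite[Corollary 1.2]{NTV}, there is such a $w$ in $\RR^5$ for a positively homogeneous Isaacs operator $F_0$. Then $\frac12|x|^2+\eps w$ solves one fixed obstacle problem for all small $\eps>0$, and again $\EE=\{0\}$. We do not claim that $\EE$ is empty in Theorem \ref{ThmC}, nor that our exponents are optimal.

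The paper is organized as follows. Section \ref{sec:prelim} collects standard facts. Section \ref{sec:jacobi} characterizes regular points by Jacobi fields. Section \ref{sec:linear} carries out the two linearizations, and Section \ref{sec:monneau} deduces the Monneau type inequality. Section \ref{sec:liouville} proves the Liouville theorem. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{sec:singular}, and Theorem \ref{ThmC} in Section \ref{sec:concave}.

\begin{notns}\hfill
\begin{enumerate}
\item $Z(u)=\{u=0\}$ is the contact set. We write $\Gamma(u)$ and $\EE(u)$ when $u$ has to be specified.
\item Matrices carry the inner product $A:B=\tr AB$ and its norm.
\item A \emph{Pucci subsolution} satisfies $\mathcal M^+_{\lambda,\Lambda}(D^2v)\ge0$, a \emph{Pucci supersolution} satisfies $\mathcal M^-_{\lambda,\Lambda}(D^2v)\le0$, and a \emph{Pucci solution} satisfies both.
\item $C^{1,\log^\beta}$ means that first derivatives have modulus of continuity $C|\log r|^{-\beta}$.
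\item Positive constants $c,C$ and exponents $\alpha,\beta\in(0,1)$ may change from line to line.
\end{enumerate}
\end{notns}

\section{Preliminaries}\label{sec:prelim}

We use the theory in \cite{CC} freely. The difference of a subsolution and a supersolution of $F(D^2v)=1$ is a Pucci subsolution. Pucci subsolutions satisfy the local maximum principle in every $L^p$, $p>0$. Nonnegative Pucci supersolutions satisfy the weak Harnack inequality in $L^{p_0}$ for some $p_0>0$. The following properties of solutions of \eqref{problem} are standard and do not use convexity.

\begin{enumerate}
\item[(P1)] We have $0\le F(D^2u)\le1$ in the viscosity sense. Hence, if $u(x_0)=0$ and $B_{2r}(x_0)\subset\Omega$, the Harnack inequality and the $C^{1,\alpha}$ estimate give $\|u_{x_0,r}\|_{C^{1,\alpha}(B_1)}\le C$. In particular $u\le Cd^2$ and $|Du|\le Cd$ near $Z(u)$, where $d=\dist(\cdot,Z(u))$.
\item[(P2)] Let $O$ be $\{u>0\}$ or one of its components, let $x_0\in\partial O$, and let $B_{4r}(x_0)\subset\Omega$. Comparison with a paraboloid gives $\sup_{O\cap B_r(x_0)}u\ge cr^2$. By (P1), $O\cap B_{2r}(x_0)$ contains a ball of radius $cr$.
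\item[(P3)] Consequently, solutions vanishing at a given point are compact in $C^1_{\rm loc}$, limits of solutions are solutions, and limits of free boundary points are free boundary points.
\end{enumerate}

We need the small perturbation theorem of Savin \cite{S}, in the form given in \cite[Proposition 4.1]{ASS}. There $DF$ is assumed to be uniformly continuous, but the proof uses this only on a bounded set of matrices.

\begin{lem}\label{savin}
There are $\eps_0,C>0$ with the following property. Let $F(D^2h)=1$ in $B_1$, and let $q$ be a quadratic polynomial with $F(D^2q)=1$ and $\dist(D^2q,\KK)\le1$. If $\|h-q\|_{L^\infty(B_1)}\le\eps_0$, then
\[
\|h-q\|_{C^{2,1/2}(B_{1/2})}\le C\|h-q\|_{L^\infty(B_1)} .
\]
\end{lem}

\begin{lem}\label{onesided}
Let $u$ be a solution in $B_{2r}(x_0)$ with $u(x_0)=0$, and let $P\in\KK$. If $u-p_P\ge-N$ in $B_{2r}(x_0)$, then $|u-p_P|\le CN$ in $B_r(x_0)$.
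\end{lem}
\begin{proof}
The function $u-p_P+N$ is a nonnegative Pucci supersolution, and it is at most $N$ at $x_0$. The function $(u-p_P)^+$ is a Pucci subsolution, because $u>0$ wherever $u>p_P$. Apply the weak Harnack inequality to the first and the local maximum principle to the second.
\end{proof}

The next lemma is a known consequence of the Alt--Caffarelli--Friedman formula \cite{ACF}. We need it for functions that may be discontinuous.

\begin{lem}\label{acf}
Let $f_1,f_2\ge0$ be subharmonic in $\RR^n$, with $f_1f_2=0$ a.e. and $\sup_{B_R}f_i=o(R)$ as $R\to\infty$. Then $f_1\equiv0$ or $f_2\equiv0$.
\end{lem}
\begin{proof}
Put $I(f,r)=r^{-2}\int_{B_r}|Df|^2|x|^{2-n}$. A nonnegative subharmonic $f$ belongs to $H^1_{\rm loc}$ and satisfies $I(f,1)\le C\sup_{B_2}f^2$. By \cite{CJK}, two such functions with zero product satisfy
\[
I(f_1,r)I(f_2,r)\le C\big(1+I(f_1,1)+I(f_2,1)\big)^2\qquad\text{for small }r.
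\]
Continuity is not needed here; see \cite[Theorem 2.8]{BV} and \cite{V}. Apply this to $Kf_i(Rx)/R$ at radius $r/R$, and let $R\to\infty$ and then $K\to\infty$. We obtain $I(f_1,r)I(f_2,r)=0$ for all $r$. So one of the functions is constant, and the lemma follows.
\end{proof}

\section{Jacobi Fields}\label{sec:jacobi}

Let $u$ be a solution, $\xi\in\RR^n$ and $t\in\RR$. The functions
\[
u_\tau(x)=(1+\tau t)^{-2}u\big(x+\tau(\xi+tx)\big)
\]
are solutions, and $u_\tau=u+\tau Ju+o(\tau)$ locally uniformly, where
\[
Ju=(\xi+tx)\cdot Du-2tu .
\]
We call $Ju$ a \emph{Jacobi field} of $u$. These form a vector space. By taking limits of $(u_\tau-u)/\tau$, we see that $Ju$ is a Pucci solution in $\{u>0\}$. On open subsets of $\{u>0\}$ where $u\in C^2$, it is a viscosity solution of $DF(D^2u):D^2(Ju)=0$. Since $Ju=0$ on $Z(u)$, the functions $(Ju)^\pm$ and $|Ju|$ are Pucci subsolutions in $\Omega$.

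The classical proof of directional monotonicity \cite{PSU} compares a derivative of $u$ with $u$ itself, which is a strict subsolution of the linearized equation when $F$ is convex. We compare with $|Du|^2$ instead. This is Bernstein's device, carried out by sup-convolution because $u$ need not be $C^2$.

\begin{lem}\label{bernstein}
There is $c_0=c_0(n,\lambda,\Lambda)>0$ with the following property. If $\overline{B_r(x_0)}\subset\Omega$ and $Ju-|Du|^2\ge-c_0r^2$ in $B_r(x_0)$, then $Ju(x_0)\ge|Du(x_0)|^2$.
\end{lem}
\begin{proof}
For small $\tau>0$ let $u^\tau(x)=\max_y\{u(y)-|x-y|^2/(4\tau)\}$, where $y$ ranges over a slightly larger closed ball. Since $u\in C^1$, we have $u^\tau=u+\tau|Du|^2+o(\tau)$ uniformly in $\overline{B_r(x_0)}$, and the maximum is attained in the interior. Put $a_0=1/(n\Lambda)$. We claim that
\begin{equation}\label{strict}
F(D^2u^\tau)\ge1+\tfrac12\lambda a_0^2\tau\qquad\text{in }\{u^\tau>0\}\cap B_r(x_0).
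\end{equation}
Let $\varphi$ touch $u^\tau$ from above at a point $x$ of this set, let $X=D^2\varphi(x)$, and let $y$ be a maximizer. Then $u(y)>0$. For every $T\in\mathcal S$, the function
\[
z\mapsto\varphi(x+Tz)+|x-y+(T-I)z|^2/(4\tau)
\]
touches $u(y+z)$ from above at $z=0$. Hence $F\big(TXT+(T-I)^2/(2\tau)\big)\ge1$. The choice $T=I$ shows that $X$ has an eigenvalue $a\ge a_0$, with a unit eigenvector $\nu$. Now take $T=I-s\,\nu\otimes\nu$ with $s=\tau a_0\le1$. Then
\[
TXT+\frac{(T-I)^2}{2\tau}=X+\Big((s^2-2s)a+\frac{s^2}{2\tau}\Big)\nu\otimes\nu\le X-\tfrac12\tau a_0^2\,\nu\otimes\nu,
\]
and \eqref{strict} follows.

Let $c_0=\lambda a_0^3/8$ and $v=u^\tau-2c_0\tau|x-x_0|^2$. By \eqref{strict}, $F(D^2v)\ge1$ in $\{v>u_\tau\}$. On $\partial B_r(x_0)$ we have $v-u_\tau\le-c_0r^2\tau+o(\tau)<0$. The comparison principle gives $v(x_0)\le u_\tau(x_0)$, and we let $\tau\to0$.
\end{proof}

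\begin{lem}\label{stable}
Let $u_k\to U$ be solutions in $B_{2r}(x_0)$, and suppose that $JU>0$ in $\{U>0\}$. Then there is $K$ such that $|Du_k|\le KJu_k$ in $B_{r/2}(x_0)$ for all large $k$.
\end{lem}
\begin{proof}
The part of $\overline{B_r(x_0)}$ where $|DU|+|DU|^2\ge c_0r^2/8$ is a compact subset of $\{U>0\}$. So $KJU-|DU|-|DU|^2\ge-c_0r^2/8$ in $B_r(x_0)$ for large $K$. The same holds for $u_k$ with $c_0r^2/4$. Apply Lemma \ref{bernstein} to $KJu_k-\nu\cdot Du_k$ in balls of radius $r/2$, for every unit vector $\nu$.
\end{proof}

We say that $u$ is \emph{monotone} in a ball if, for some $\xi\in\RR^n$,
\begin{equation}\label{monotone}
|Du|\le\xi\cdot Du
\end{equation}
in that ball. In this case $\xi\cdot Du>0$ wherever $u>0$, by the strong maximum principle. The next lemma is the usual boundary Harnack argument. We include a proof because Lemma \ref{bernstein} makes it short.

\begin{lem}\label{c1alpha}
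If \eqref{monotone} holds in a ball $B$, then $\Gamma\cap B$ lies on a Lipschitz graph whose constant depends only on $|\xi|$. It is locally a $C^{1,\alpha}$ hypersurface, and at each of its points the blow-up is unique and is a half-space solution.
\end{lem}
\begin{proof}
We may assume $\xi=Le_n$ with $L\ge1$. Then $u$ is nondecreasing in the directions $e_n+\zeta$, $|\zeta|\le1/L$, which gives the first assertion. After rescaling at a free boundary point, assume $0\in\Gamma$ and $B_2\subset B$. Constants may now depend on $L$.

Let $\theta=1/(8L)$ and $\bar x=e_n/2$. Suppose that $x\in B_{2\theta}$ and $B_\delta(x)\subset\{u>0\}$ with $\delta\le\theta$. Then the $\delta$-neighborhood of the segment $[x,\bar x]$ lies in $\{u>0\}\cap B_1$. So the values at $x$ and $\bar x$ of a nonnegative Pucci solution in $\{u>0\}\cap B_1$ are comparable, with a constant depending on $\delta$. By (P1) and (P2) there is such a point $x$ with $\delta\ge c$ and $|Du(x)|\ge c$. Hence $u_n(\bar x)\ge c$.

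Let $a$ and $b$ be the infimum and supremum of $u_i/u_n$ in $\{u>0\}\cap B_1$, and suppose $a<b$. The Jacobi fields $(u_i-au_n)/(b-a)$ and $(bu_n-u_i)/(b-a)$ are nonnegative in $B_1$ and add up to $u_n$. One of them, say $g$, satisfies $g(\bar x)\ge c$. At points of $B_{2\theta}$ at distance at least $\delta$ from $Z(u)$ we have $g\ge c(\delta)$, and at the other points $|Du|\le C\delta$. Choosing $\delta$ small and then $K$ large, we get $Kg-u_n-|Du|^2\ge-c_0\theta^2$ in $B_{2\theta}$. Lemma \ref{bernstein} gives $Kg\ge u_n$ in $B_\theta$. Thus the oscillation of $u_i/u_n$ drops by the factor $1-1/K$.

By iteration, there is a unit vector $\nu$ with $\big|Du/|Du|-\nu\big|\le Cr^\alpha$ in $\{u>0\}\cap B_r$. It follows that $\Gamma\cap B_r\subset\{|x\cdot\nu|\le Cr^{1+\alpha}\}$ and that every blow-up at $0$ is a nondecreasing function of $x\cdot\nu$. This proves the lemma.
\end{proof}

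\begin{prop}\label{regular}
For a solution $U$ and $x_0\in\Gamma(U)$, the following are equivalent.
\begin{enumerate}[(i)]
\item $x_0$ is regular.
\item Some Jacobi field of $U$ is positive in $\{U>0\}$ near $x_0$.
\item $U$ is monotone near $x_0$.
\end{enumerate}
In this case, if solutions $u_k$ converge to $U$, then for large $k$ they satisfy \eqref{monotone} in a fixed ball around $x_0$ with a fixed $\xi$.
\end{prop}
\begin{proof}
We have seen that (iii) implies (i) and (ii). If (i) holds, some blow-up $U_0$ is monotone in $\RR^n$. The same is true under (ii). Indeed, Lemma \ref{stable} gives $|DU|\le KJU$ near $x_0$, which in the limit becomes $|DU_0|\le K(\xi+tx_0)\cdot DU_0$. In both cases a directional derivative of $U_0$ is positive in $\{U_0>0\}$. Lemma \ref{stable}, applied to the rescalings that converge to $U_0$, gives (iii). The last assertion also follows from Lemma \ref{stable}.
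\end{proof}

In particular, the regular set is open in $\Gamma$ and disjoint from $\Sigma$.

\section{Analysis of the Linearized Problem}\label{sec:linear}

In Sections \ref{sec:linear}--\ref{sec:singular} we fix $P_*\in\KK$, and constants may depend on it. After a linear change of variables, which preserves (H1) and (H2) up to the values of $\lambda$ and $\Lambda$, we assume
\[
DF(P_*)=I .
\]
We write $p_*=p_{P_*}$ and $V=\ker P_*$. Let $e$ be a unit eigenvector for the largest eigenvalue of $P_*$, so that $e\perp V$.

Let $u$ be a solution near $\overline{B_r}$ with $u(0)=0$. For $P\in\KK$ define
\[
E(r,P)=r^{-2}\sup_{B_r}|u-p_P| .
\]
Let $h_r$ solve $F(D^2h_r)=1$ in $B_r$ with $h_r=u$ on $\partial B_r$. By comparison,
\[
h_r\le h_s\le u\ \text{ in }B_s\ \text{ for }s\le r,\qquad|h_r-p_P|\le r^2E(r,P)\ \text{ in }B_r .
\]
If $E(r,P_*)$ is small, then $h_r\in C^{2,1/2}(B_{r/2})$. Let $q_r$ be its second order Taylor polynomial at $0$, and let $A_r=D^2q_r$, so that $F(A_r)=1$. With a ratio $\rho\le1/4$ fixed in the next lemma, set
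\begin{align*}
\omega(r)&=r^{-2}(h_{\rho r}-h_r)(0),&b(r)&=r^{-2}\sup_{B_{r/2}}|h_r-q_r|,\\
m(r)&=\omega(r)+b(r),&\delta(r)&=r^{-2}\sup_{B_{r/2}}|h_r-p_{A_r}| .
\end{align*}
Let $\kappa(r)$ be the least $\kappa\ge0$ with $A_r\ge-\kappa I$. By the minimum principle,
\begin{equation}\label{minomega}
\min_{\partial B_{\rho r}}(u-h_r)\le r^2\omega(r).
\end{equation}
If $E(r,P)$ is small, Lemma \ref{savin} and the inequality $h_{\rho r}(0)\le0$ give
\begin{equation}\label{trivial}
|A_r-P|+m(r)\le CE(r,P).
\end{equation}

\begin{lem}\label{basic}
There are $\rho\in(0,1/4]$ and $\beta_0\in(0,1)$ such that, if $E(r,P_*)$ is small enough,
\begin{gather}
b(\rho r)\le\tfrac12b(r)+C\omega(r),\label{brec}\\
E(\rho r,P)\le C\big(|A_r-P|+\delta(r)\big)\quad\text{for all }P\in\KK,\label{Eupper}\\
\dist(A_r,\KK)\le C\kappa(r),\qquad\kappa(r)\le Cm(r)^{\beta_0}.\label{kappa}
\end{gather}
\end{lem}
\begin{proof}
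Take $r=1$ and omit it from the notation. Lemma \ref{savin}, applied in $B_{1/2}$, gives $|h_1-q_1|\le Cb|x|^{5/2}$ in $B_{1/4}$. The Harnack inequality gives $0\le h_\rho-h_1\le C\omega$ in $B_{\rho/2}$. Hence $|h_\rho-q_1|\le C(\rho^{5/2}b+\omega)$ in $B_{\rho/2}$. By Lemma \ref{savin}, $q_\rho-q_1$ obeys the same bound. So $b(\rho)\le C\rho^{1/2}b+C\rho^{-2}\omega$ with $C$ independent of $\rho$. We fix $\rho$ so that \eqref{brec} holds.

Since $u\ge h_1$, \eqref{Eupper} follows from Lemma \ref{onesided}.

The matrix $A'=A_1+\kappa I$ is nonnegative and $1\le F(A')\le1+n\Lambda\kappa$. So $\theta A'\in\KK$ for some $\theta\le1$, and $\lambda(1-\theta)\tr A'\le n\Lambda\kappa$. This is the first part of \eqref{kappa}. For the second, we may assume $\kappa>64b$. Choose a unit vector $y$ with $A_1y=-\kappa y$ and $Dq_1(0)\cdot y\le0$. Since $q_1(0)\le0$, we get $h_1(y/4)\le-\kappa/32+b\le-\kappa/64$. As $h_1$ is Lipschitz in $B_{1/2}$ and $u\ge0$, we have $u-h_1\ge\kappa/128$ in $B_{c\kappa}(y/4)$. The weak Harnack inequality and \eqref{minomega} give $\kappa^{1+n/p_0}\le C\omega$.
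\end{proof}

The next lemma will be used at two different orders of magnitude. It requires no uniform upper bound near the contact set.

\begin{lem}\label{linearize}
Let $u_k$ be solutions in $B_R$, let $F(D^2f_k)=1$ in $B_R$, and suppose that $u_k,f_k\to p_*$ locally uniformly. Let $0<\eps_k\to0$, and suppose that $w_k=(u_k-f_k)/\eps_k$ satisfies
\[
w_k\ge-C_0\ \text{ in }B_R,\qquad\inf_{B_{R/2}}w_k\le C_0 .
\]
Then the following hold along a subsequence.
\begin{enumerate}
\item The sets $Z(u_k)$ converge, in the sense of Kuratowski, to a set $Z\subset V$.
\item The lower half-relaxed limit $W$ of $w_k$ is superharmonic in $B_R$. It is harmonic in $B_R\setminus Z$, and $w_k\to W$ locally uniformly there.
\item Let $t<R$, and let $h_{k,t}$ be the function $h_t$ associated with $u_k$. Then $(h_{k,t}-f_k)/\eps_k$ converges locally uniformly in $B_t$ to the Poisson integral $H_t$ of $W|_{\partial B_t}$.
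\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear, since $p_*>0$ off $V$. By Lemma \ref{savin}, $D^2f_k\to P_*$ locally uniformly. Therefore
\begin{equation}\label{tolaplace}
\eps_k^{-1}\big(F(D^2f_k(x)+\eps_kX)-F(D^2f_k(x))\big)\to\tr X
\end{equation}
locally uniformly in $(x,X)$. The functions $w_k$ are Pucci supersolutions, so they are bounded in $L^{p_0}_{\rm loc}$. Near any point outside $Z$ they are eventually Pucci solutions, hence locally bounded and equicontinuous. We pass to a subsequence that converges off $Z$. Then (2) follows from \eqref{tolaplace} and the stability of viscosity solutions.

The functions $(h_{k,t}-f_k)/\eps_k$ are Pucci solutions in $B_t$ that lie between $-C_0$ and $w_k$. By the Harnack inequality they are locally bounded. By \eqref{tolaplace}, each subsequential limit $H$ is harmonic, and $-C_0\le H\le W$. Near a point of $\partial B_t\setminus Z$ these functions are uniformly bounded and their boundary values converge uniformly. A barrier shows that $H$ attains the value $W$ continuously at such a point. The set $Z\cap\partial B_t$ has zero surface measure, so Fatou's lemma in the Poisson formula gives $H\ge H_t$. On the other hand, $H(0)$ is at most the mean of $W$ over $\partial B_s$ for every $s<t$. These means tend to $H_t(0)$ as $s\to t$. Hence $H=H_t$.
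\end{proof}

Write $-\Delta W=|\partial B_1|\,\mu$. Then $\mu\ge0$ is supported in $Z$. For $0<t<s<R$,
\begin{align}
(H_t-H_s)(0)&=\int_t^s\tau^{1-n}\mu(B_\tau)\,d\tau,\label{green0}\\
D^2(H_t-H_s)(0)&=(n+2)\int_t^s\tau^{-n-3}\int_{B_\tau}\big(n\,y\otimes y-|y|^2I\big)\,d\mu(y)\,d\tau.\label{green2}
\end{align}
Indeed, let $Q$ be a homogeneous harmonic polynomial of degree $l$, and let $a(\tau)$ be the mean of $\tau^{-l}W(\tau y)Q(y)$ over $y\in\partial B_1$. Green's identity gives $a'(\tau)=-\tau^{1-n-2l}\int_{B_\tau}Q\,d\mu$. For $Q=1$ we have $a(\tau)=H_\tau(0)$. For $Q=ny_iy_j-|y|^2\delta_{ij}$ we have $(n+2)a(\tau)=\partial_{ij}H_\tau(0)$.

Since $y\cdot e=0$ on $Z$, \eqref{green2} implies
\begin{equation}\label{greene}
-\partial_{ee}(H_t-H_s)(0)=(n+2)\int_t^s\tau^{-n-3}\int_{B_\tau}|y|^2\,d\mu(y)\,d\tau.
\end{equation}

We now come to the main step. The errors in (b) and (c) below are proportional to $m$, which may be far smaller than $M$. This will make them summable over all scales.

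\begin{lem}\label{onestep}
For every $\sigma\in(0,1)$ there are $\eta>0$ and $L\ge\rho^{-2}$, a power of $1/\rho$, with the following property. Let $u$ be a solution near $\overline{B_{Lr}}$ with $u(0)=0$. Let $P\in\KK$ with $|P-P_*|\le\eta$, and suppose that
\[
E(t,P)\le M\le\eta\qquad\text{for }r/L\le t\le Lr .
\]
Then
\begin{enumerate}[(a)]
\item $\delta(r)\le\sigma M$;
\item $\omega(r)\le\frac12\omega(\rho r)+\rho^{-2}(A_r-A_{\rho r})e\cdot e+\sigma m(r/\rho)$;
\item $|A_{\rho r}-P|^2\le|A_r-P|^2+\sigma Mm(r/\rho)$;
\item $\kappa(r)\le\sigma M$, provided that $P$ has rank one.
\end{enumerate}
\end{lem}
\begin{proof}
Take $r=1$. If the lemma fails, there are $u_k$, $P_k\to P_*$, $0<M_k\to0$ and $L_k\to\infty$ for which one of (a)--(d) fails for every $k$. We pass to subsequences without further mention.

\emph{Step 1: the first linearization.} The functions $v_k=(u_k-p_{P_k})/M_k$ satisfy $|v_k|\le\max\{|x|,1/L_k\}^2$ in $B_{L_k}$. Applying Lemma \ref{linearize} in every ball, we obtain a closed set $Z\subset V$ and a superharmonic function $v$ in $\RR^n$ that is harmonic off $Z$ and satisfies $|v|\le|x|^2$. We claim that
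\begin{equation}\label{vquadratic}
v=p_B\quad\text{for some }B\in\mathcal S\text{ with }\tr B=0 .
\end{equation}
It suffices to show that $v$ is harmonic. Let $\gamma_k$ be the second largest eigenvalue of $P_k$.

Suppose first that $\gamma_k/M_k\to\infty$. On $Z(u_k)\cap B_R$ we have $p_{P_k}\le M_kR^2$ for large $k$. So $Z$ lies in a subspace of codimension two, and is removable for the locally bounded function $v$.

Suppose now that $\gamma_k\le CM_k$. Then $V$ is a hyperplane. By ellipticity, there are matrices $\tilde P_k\in\KK$ of rank one with $|\tilde P_k-P_k|\le CM_k$. We take $\tilde P_k=P_k$ if $P_k$ has rank one. Since $F(P_k)=F(\tilde P_k)$, the matrices $(P_k-\tilde P_k)/M_k$ converge to a trace-free matrix $B'$. So $\tilde v_k=(u_k-p_{\tilde P_k})/M_k$ has the lower limit $\tilde v=v+p_{B'}$, and $\Delta\tilde v=\Delta v$.

The functions $\tilde v_k$ are locally uniformly bounded Pucci supersolutions, and they are nonnegative on the hyperplanes $V_k=\ker\tilde P_k$. A barrier gives $\tilde v_k\ge-C\dist(\cdot,V_k)$ locally. Hence $\tilde v\ge0$ on $V$. If $x_k\in Z(u_k)$ converge to a point of $Z$, Lemma \ref{onesided} gives $|\tilde v_k|\le Cs+o(1)$ in $B_s(x_k)$ for $s\le1$. Hence $|\tilde v|\le C\dist(\cdot,Z)$ locally. Thus $\tilde v$ is locally Lipschitz, superharmonic, nonnegative on $V$, and harmonic off $V\cap\{\tilde v=0\}$. That is, it solves the thin obstacle problem.

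The odd part of $\tilde v$ with respect to $V$ is harmonic, hence a homogeneous quadratic polynomial. If the even part is not zero, its Almgren frequency is nondecreasing \cite{ACS,PSU}. The bound $C|x|^2$ at zero and at infinity forces the frequency to equal $2$ at all radii. So $\tilde v$, and therefore $v$, is $2$-homogeneous. For $W=v$, the matrix $D^2H_t(0)$ is then independent of $t$. By \eqref{greene}, $\Delta v$ is supported at the origin, which is removable. This proves \eqref{vquadratic}.

By Lemmas \ref{linearize} and \ref{savin}, for every fixed $t>0$,
\begin{equation}\label{firstlimit}
\frac{h_{k,t}-p_{P_k}}{M_k}\to p_B\ \text{ locally uniformly in }B_t,\qquad\frac{A_{k,t}-P_k}{M_k}\to B .
\end{equation}
This gives (a) for large $k$. If the $P_k$ have rank one, then $p_B=\tilde v\ge0$ on $V$. If in addition $A_{k,1}y_k\cdot y_k<-\sigma M_k$ for unit vectors $y_k\to y$, then \eqref{firstlimit} and $P_k\ge0$ give $y\in V$ and $By\cdot y\le-\sigma$, which is impossible. This gives (d). Finally, $h_{k,t}\le0\le p_{P_k}$ on $Z(u_k)\cap B_t$, so \eqref{firstlimit} implies
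\begin{equation}\label{signB}
By\cdot y\le0\qquad\text{for all }y\in Z .
\end{equation}

\emph{Step 2: the second linearization.} Let $R=1/\rho$, and let $m_k$ be the value of $m(R)$ for $u_k$. By \eqref{trivial}, $m_k\to0$. If $m_k=0$, then $u_k=h_{k,R}$ by \eqref{minomega} and the strong maximum principle, and (b) and (c) are trivial. So assume $m_k>0$.

By \eqref{minomega}, Lemma \ref{linearize} applies in $B_R$ with $f_k=h_{k,R}$ and $\eps_k=m_k$. Let $H_t$ and $\mu$ be the resulting functions and measure. The measure $\mu$ is supported in the set $Z$ of Step 1. For fixed $t\le1$, the functions
\[
\frac{h_{k,t}-q_{k,R}}{m_k}=\frac{h_{k,t}-h_{k,R}}{m_k}+\frac{h_{k,R}-q_{k,R}}{m_k}
\]
are bounded in $B_{t/2}$. By Lemma \ref{savin} they are bounded in $C^{2,1/2}(B_{t/4})$. Consequently
\[
\frac{A_{k,\rho}-A_{k,1}}{m_k}\to X:=D^2(H_\rho-H_1)(0).
\]
By \eqref{green0} and \eqref{greene},
\begin{align*}
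\lim_{k\to\infty}\frac{\omega_k(1)-\rho^n\omega_k(\rho)}{m_k}
&=\int_\rho^1\tau^{1-n}\mu(B_\tau\setminus B_{\rho\tau})\,d\tau\\
&\le\rho^{-2}\int_\rho^1\tau^{-1-n}\int_{B_\tau}|y|^2\,d\mu\,d\tau\le-\rho^{-2}Xe\cdot e .
\end{align*}
This gives (b) for large $k$. By \eqref{firstlimit}, \eqref{green2} and $\tr B=0$,
\begin{align*}
\lim_{k\to\infty}\frac{|A_{k,\rho}-P_k|^2-|A_{k,1}-P_k|^2}{M_km_k}&=2X:B\\
&=2n(n+2)\int_\rho^1\tau^{-n-3}\int_{B_\tau}By\cdot y\,d\mu\,d\tau .
\end{align*}
The last expression is nonpositive by \eqref{signB}. So (c) also holds for large $k$, and we have reached a contradiction.
\end{proof}

\section{A Monneau Type Inequality}\label{sec:monneau}

The next theorem does not assume that the origin is singular. Its last term accounts for the possibility that the contact set becomes thick near the scale $s$.

\begin{thm}\label{monneau}
There are $\eta_0,\alpha,C>0$ with the following property. Let $u$ be a solution near $\overline{B_R}$ with $u(0)=0$, let $P\in\KK$ with $|P-P_*|\le\eta_0$, and let $0<s<R$. If $E(t,P)\le\eta_0$ for $s\le t\le R$, then
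\begin{equation}\label{quasi}
E(r,P)\le CE(R,P)+(s/r)^\alpha\qquad\text{for }s\le r\le R,
\end{equation}
and
\begin{equation}\label{dini}
\sum_{j\ge0,\ \rho^jR\ge s}m(\rho^jR)\le C .
\end{equation}
\end{thm}
\begin{proof}
Let $\sigma$ be small, to be chosen, and take $\eta_0\le1/2$ and $L$ from Lemma \ref{onestep}. Constants $C$ are independent of $\sigma$ until it is fixed. Put $M(\tau)=\max_{\tau\le t\le R}E(t,P)$. We claim that
\begin{equation}\label{halving}
M(L\tau)\le CL^2E(R,P)+\tfrac12M(\tau)\qquad\text{for }s\le\tau\le R/L .
\end{equation}
Let $M=M(\tau)$ and $r_j=\rho^jR/L$. Since $E(t,P)\le(t'/t)^2E(t',P)$ for $t\le t'$, the claim is trivial if $r_0<L\tau$. Otherwise let $N$ be the last index with $r_N\ge L\tau$. Lemma \ref{onestep} applies at $r_0,\dots,r_N$. Write $\omega_j=\omega(r_j)$, $A_j=A_{r_j}$, and so on. By \eqref{trivial}, $|A_j-P|+m_j\le CM$ for $-1\le j\le N+1$.

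We sum (b), in which the matrix terms telescope, and we sum \eqref{brec}. This gives
\[
\sum_{j=0}^N\omega_j\le CM+2\sigma\sum_{j=0}^Nm_j,\qquad\sum_{j=0}^Nb_j\le CM+C\sum_{j=0}^N\omega_j .
\]
For small $\sigma$ it follows that
\begin{equation}\label{sum}
\sum_{j=-1}^Nm_j\le CM .
\end{equation}
Next we sum (c). By \eqref{sum},
\[
|A_j-P|^2\le|A_0-P|^2+C\sigma M^2\qquad\text{for }0\le j\le N .
\]
Moreover $|A_0-P|\le CE(r_0,P)\le CL^2E(R,P)$. By (a) and \eqref{Eupper},
\[
E(r_{j+1},P)\le CL^2E(R,P)+C\sqrt\sigma M\qquad\text{for }0\le j\le N .
\]
With a larger $C$, this bound holds for $E(t,P)$ at every $t\in[r_{N+1},R]$. Since $r_{N+1}<L\tau$, we obtain \eqref{halving} by fixing $\sigma$ small.

Iteration of \eqref{halving} gives $M(L^is)\le CE(R,P)+2^{-i}\eta_0$ as long as $L^is\le R$. This is \eqref{quasi} with $\alpha=\log2/\log L$. Finally, \eqref{sum} with $\tau=s$ contains all but a bounded number of the terms in \eqref{dini}, and those are controlled by \eqref{trivial}.
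\end{proof}

\section{A Liouville Theorem}\label{sec:liouville}

This section is devoted to the following result.

\begin{thm}\label{liouville}
Let $U$ be a solution in $\RR^n$ with $|U-p_*|\le C(1+|x|)^{2-\alpha}$ for some $C,\alpha>0$. Then either $U=p_*(\cdot-z)$ for some $z\in\RR^n$, or every point of $\Gamma(U)$ is regular.
\end{thm}

We may assume that $\Gamma(U)\ne\emptyset$. The rescalings $U_R=U_{0,R}$, $R\ge1$, are bounded in $C^{1,\beta}_{\rm loc}$. By interpolation, after decreasing $\alpha$,
\begin{equation}\label{gradient}
|DU(x)-P_*x|\le C(1+|x|)^{1-\alpha}.
\end{equation}
By Lemma \ref{savin}, $D^2U_R\to P_*$ locally uniformly off $V$ as $R\to\infty$. If $g$ is a Jacobi field of $U$, then $g(R\,\cdot)$ is one of $U_R$. The properties listed at the start of Section \ref{sec:jacobi} therefore imply the following.

\begin{enumerate}
\item[(C)] Let $R_k\to\infty$, and let $g_k$ be locally uniformly bounded Jacobi fields of $U_{R_k}$. Then a subsequence converges locally uniformly in $\RR^n\setminus V$ to a harmonic function $G$. If $\sup_{B_1}|g_k|\ge1$, then $G\not\equiv0$.
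\end{enumerate}
The last assertion holds because $\sup_{B_1}|g_k|\le C\|g_k\|_{L^1(B_2)}$ and $V$ has measure zero.

Sign criteria like the next lemma are known for the Laplacian \cite{EFW} and, when the recession cone of the contact set has codimension at least two, for convex operators \cite{BDJK}.

\begin{lem}\label{sign}
Let $g\not\equiv0$ be a Jacobi field of $U$ with $|g|\le C(1+|x|)^\gamma$ for some $\gamma\in(0,1)$. Then $g$ or $-g$ is positive in all of $\{U>0\}$.
\end{lem}
\begin{proof}
Let $S(R)=\sup_{B_R}|g|$. If $g$ changes sign, let $T(R)=\min\{\sup_{B_R}g^+,\sup_{B_R}g^-\}$. Otherwise let $T\equiv1$. Choose $\eps>0$ and $\gamma'<1$ with $(1+\eps)\gamma<\gamma'$. The function $R^{-\gamma'}S(R)T(R)^\eps$ is eventually positive and tends to zero. Let $R_k$ maximize it on $[k,\infty)$. Since $S$ and $T$ are nondecreasing,
\begin{equation}\label{doubling}
S(tR_k)\le t^{\gamma'}S(R_k)\ \text{ for }t\ge1,\qquad T(2R_k)\le CT(R_k).
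\end{equation}
By (C), along a subsequence $g_k=g(R_k\,\cdot)/S(R_k)$ converges off $V$ to a harmonic function $G\not\equiv0$ with sublinear growth.

Let $G_\pm$ be the upper half-relaxed limits of $g_k^\pm$. They are Pucci subsolutions in $\RR^n$. Off the hyperplane $\Pi=e^\perp$ they equal $G^\pm$ and are subharmonic. We claim that they are subharmonic in $\RR^n$. Otherwise $G_\pm-\varphi$ has a strict local maximum at a point where $\Delta\varphi<0$, for some smooth $\varphi$. For small $t>0$, the function $G_\pm-\varphi+t|x\cdot e|$ has a local maximum at a nearby point, which must lie on $\Pi$. Then $G_\pm-\varphi+K(x\cdot e)^2$ has a local maximum at that point for every $K$. This is impossible for a Pucci subsolution.

By Lemma \ref{acf}, after changing the sign of $g$ we have $G_-\equiv0$. If $G$ vanished at a point off $\Pi$, it would vanish on one side of $\Pi$. Then $G_+$ and its reflection in $\Pi$ would contradict Lemma \ref{acf}. So $G>0$ off $\Pi$, and
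\begin{equation}\label{smallset}
|\{g_k\le0\}\cap B_2|\to0 .
\end{equation}
The local maximum principle gives $\sup_{B_1}g_k^-\le o(1)\sup_{B_2}g_k^-$. Also $g_k^-\to0$ locally uniformly, so $\sup_{B_1}g_k^+=1$ for large $k$. If $g$ changed sign, we would get $T(R_k)\le o(1)T(2R_k)$, against \eqref{doubling}. Hence $g\ge0$.

If $g$ vanished at a point of $\{U>0\}$, it would vanish on a whole component $O$. By (P2), $|O\cap B_R|\ge cR^n$ for large $R$. This contradicts \eqref{smallset}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
For $\xi\in V$, \eqref{gradient} gives $|\xi\cdot DU|\le C(1+|x|)^{1-\alpha}$. If one of these derivatives does not vanish identically, Lemma \ref{sign} and Proposition \ref{regular} show that every free boundary point is regular.

Otherwise $U$ is invariant along $V$. Restricting $U$ and $F$ to $V^\perp$, we may assume $P_*>0$, now with $n\ge1$. If $n=1$, then $Z(U)$ is a point or an interval, and the conclusion is clear. Let $n\ge2$, and set
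\[
g_\xi=(x+\xi)\cdot DU-2U,\qquad\Theta(R)=\min_{\xi\in\RR^n}\sup_{B_R}|g_\xi| .
\]
For large $R$, \eqref{gradient} shows that $\sup_{B_R}|\xi\cdot DU|$ is comparable to $R|\xi|$. So the minimum is attained at some $\xi(R)$, and
\begin{equation}\label{xi}
R\,|\xi(2R)-\xi(R)|\le C\Theta(2R).
\end{equation}
The function $\Theta$ is nondecreasing, and $\Theta(R)\le\sup_{B_R}|g_0|\le CR^{2-\alpha}$.

If $\Theta\equiv0$, then \eqref{xi} gives $g_\xi\equiv0$ for some $\xi$. Then $U$ is $2$-homogeneous about $-\xi$, and hence $U=p_*(\cdot+\xi)$.

Otherwise fix $\gamma\in(2-\alpha,2)$, and choose $R_k\to\infty$ as in the previous proof, so that $0<\Theta(tR_k)\le t^\gamma\Theta(R_k)$ for $t\ge1$. Since $\gamma>1$, summing \eqref{xi} over dyadic radii gives
\[
|g_{\xi(R_k)}(R_kx)|\le C\Theta(R_k)(1+|x|)^\gamma .
\]
By (C), a subsequence of $g_{\xi(R_k)}(R_k\,\cdot)/\Theta(R_k)$ converges off the origin to a harmonic function. This function is bounded near the origin and has subquadratic growth, so it is affine. Adding $\zeta\Theta(R_k)/R_k$ to $\xi(R_k)$ adds $P_*\zeta\cdot x$ to the limit. Thus we find $\xi_k$ such that $g_{\xi_k}(R_k\,\cdot)/\Theta(R_k)$ converges off the origin to a constant. By the definition of $\Theta$ and (C), this constant is not zero.

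For large $k$, one of $\pm g_{\xi_k}$ is therefore positive on $\partial B_{R_k}$. By the maximum principle it is nonnegative in $B_{R_k}$. Every component of $\{U>0\}\cap B_{R_k}$ reaches $\partial B_{R_k}$, so it is positive in $\{U>0\}\cap B_{R_k}$. By Proposition \ref{regular}, all points of $\Gamma(U)\cap B_{R_k}$ are regular. We let $k\to\infty$.
\end{proof}

\section{Regularity of the Singular Set}\label{sec:singular}

At a free boundary point, a solution that starts close to $p_*$ either stays close at all scales or moves away at some scale. We treat the two cases in turn.

\begin{prop}\label{stay}
There are $\eta_1,\beta,C>0$ with the following property. Let $u$ be a solution near $\overline{B_1}$ with $u(0)=0$ and $E(t,P_*)\le\eta_1$ for all $t\le1$. Then there is $P\in\KK$ such that $E(t,P)\le C|\log t|^{-\beta}$ for $t\le1/2$. If $P$ has rank one, then $E(t,P)\le Ct^\beta$.
\end{prop}
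\begin{proof}
Let $d(t)=\min_{P\in\KK}E(t,P)$, attained at $P_t$. Then $|P_t-P_*|\le C\eta_1$ and $E(\tau,P_t)\le C\eta_1$ for all $\tau\le1$. For small $\eta_1$, we may let $s\to0$ in Theorem \ref{monneau}. Writing $m_j=m(\rho^j)$, $d_j=d(\rho^j)$, and so on, we obtain $\sum_jm_j\le C$ and
\begin{equation}\label{almostmono}
E(\tau,P_t)+|P_\tau-P_t|\le C_1d(t)\qquad\text{for }\tau\le t\le1 .
\end{equation}

Let $\sigma$ be small, take $\eta$ and $L=\rho^{-l}$ from Lemma \ref{onestep}, and choose $\eta_1$ much smaller than $\eta$. For $j\ge l$, apply part (a) at $r=\rho^j$ with $P=P_{Lr}$ and $M=C_1d_{j-l}$. Together with \eqref{Eupper} and \eqref{kappa}, this gives
\begin{equation}\label{drec}
d_{j+1}\le C(\kappa_j+\delta_j)\le Cm_j^{\beta_0}+\tfrac12d_{j-l},
\end{equation}
if $\sigma$ is small. We take the $\ell^{1/\beta_0}$ norm over finitely many $j$ and absorb the last term. It follows that $\sum_jd_j^{1/\beta_0}\le C$. By \eqref{almostmono}, $d_j\le C_1d_i$ for $i\le j$, and therefore $d_j\le Cj^{-\beta_0}$. Again by \eqref{almostmono}, $P_t$ converges to some $P\in\KK$, and $E(\tau,P)\le2C_1d(t)$ for $\tau\le t$. This proves the first assertion.

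If $P$ has rank one, apply parts (a) and (d) with this $P$ and $M=2C_1d_{j-l}$. The first inequality in \eqref{drec} then gives $d_{j+1}\le\frac12d_{j-l}$, and the second assertion follows.
\end{proof}

We fix $\eta_1\le\eta_0$ as above, and we also require $\eta_1\le\frac18P_*e\cdot e$.

\begin{prop}\label{exit}
There are $\eps_1\in(0,\eta_1/100)$ and $C$ with the following property. Let $u$ be a solution near $\overline{B_1}$ with $u(0)=0$ and $E(1,P_*)\le\eps_1$. Suppose that, for some $s\in(0,1)$,
\[
E(t,P_*)\le\eta_1\ \text{ for }s\le t\le1,\qquad E(s,P_*)=\eta_1 .
\]
Then all points of $\Gamma\cap B_{5s}$ are regular, and $\HH^{n-1}(\Gamma\cap B_{5s})\le Cs^{n-1}$.
\end{prop}
\begin{proof}
Note that $s^2\le\eps_1/\eta_1$. Suppose that the statement fails for $u_k$ and $s_k$, with $\eps_1=1/k$ and $C=k$. A subsequence of $U_k=s_k^{-2}u_k(s_k\,\cdot)$ converges to an entire solution $U$ with $U(0)=0$ and $\sup_{B_1}|U-p_*|=\eta_1$. By \eqref{quasi}, $\sup_{B_t}|U-p_*|\le t^{2-\alpha}$ for $t\ge1$.

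The only translate of $p_*$ that vanishes at the origin is $p_*$ itself, and $U\ne p_*$. By Theorem \ref{liouville}, every point of $\Gamma(U)$ is regular. By Proposition \ref{regular}, we can cover $\Gamma(U)\cap\overline{B_5}$ by finitely many balls, in each of which $U_k$ satisfies \eqref{monotone} with a fixed $\xi$ for large $k$. By (P3), these balls eventually cover $\Gamma(U_k)\cap\overline{B_5}$. Lemma \ref{c1alpha} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Since $\KK$ is compact, it suffices to treat a fixed $P=P_*$, with constants depending on $P_*$. We make the change of variables of Section \ref{sec:linear}, and let $\Gamma'$ be the image of $\Gamma\cap B_{1/2}$. There is $r_0>0$ such that $u$ is a solution with $|u-p_*|\le\eps$ near $\overline{B_{r_0}(x)}$, for every $x\in\Gamma'$.

For $x\in\Gamma'$ we have $|P_*x|^2\le Cp_*(x)\le C\eps$. Let $E_x$ denote the quantity $E$ for $u(x+\cdot)$. Then $E_x(r_0,P_*)\le C\sqrt\eps\le\eps_1$ if $\eps$ is small. Let
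\[
s(x)=\inf\{s>0: E_x(t,P_*)\le\eta_1\text{ for }s\le t\le r_0\}.
\]
If $s(x)>0$, then $x$ is regular by Proposition \ref{exit}. If $s(x)=0$, Proposition \ref{stay} shows that $x$ is singular and gives (2).

It remains to bound the measure of $\Gamma'\cap B$, where $B$ is a ball of diameter $r_0$. Let $\pi$ be the projection onto $e^\perp$. If $x,y\in\Gamma'\cap B$ and $|x-y|\ge s(x)$, then $p_*(y-x)\le\eta_1|x-y|^2$. By the choice of $\eta_1$,
\begin{equation}\label{cone}
|\pi(x)-\pi(y)|\ge\tfrac12|x-y| .
\end{equation}
So $\pi$ is bi-Lipschitz on $\{s=0\}\cap B$, and this set has bounded measure. By Vitali's lemma, there are disjoint balls $B_{s_i}(x_i)$, with $x_i\in\Gamma'\cap B$ and $s_i=s(x_i)>0$, such that the balls $B_{5s_i}(x_i)$ cover $\{s>0\}\cap B$. By \eqref{cone}, the discs in $e^\perp$ with centers $\pi(x_i)$ and radii $s_i/2$ are disjoint. Hence $\sum_is_i^{n-1}\le C$, and Proposition \ref{exit} completes the proof.
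\end{proof}

We record a consequence of Theorem \ref{ThmA} at singular points, and of Proposition \ref{regular} and Lemma \ref{c1alpha} at regular points.

\begin{lem}\label{open}
Let $u_k\to U$ be solutions, and let $x_0\in\Gamma(U)\setminus\EE(U)$. There are a ball $B$ centered at $x_0$ and a constant $K$ such that $\EE(u_k)\cap B=\emptyset$ and $\HH^{n-1}(\Gamma(u_k)\cap B)\le K$ for all large $k$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{ThmB}]
(1) If $x_0\in\Sigma$, Theorem \ref{ThmA} applies to some $u_{x_0,r}$. So the blow-up is unique, and $\Sigma$ is closed near $x_0$. Let $\varpi(r)=|\log r|^{-\beta}$. For $x,y\in\Sigma$ near $x_0$, we compare the expansions at $x$ and $y$ in $B_{|x-y|}(x)$ and find
\[
|P_x-P_y|+\frac{|P_x(x-y)|}{|x-y|}\le C\varpi(|x-y|).
\]
By Whitney's extension theorem, there is a map $\Phi\in C^{1,\log^\beta}(\RR^n;\RR^n)$ with $\Phi(x)=0$ and $D\Phi(x)=P_x$ for $x\in\Sigma$ near $x_0$. Since $P_{x_0}$ has rank $n-d$, the implicit function theorem, applied to $n-d$ components of $\Phi$, gives the manifold. The points where $P_x$ has rank one form a closed subset of $\Sigma$, and there the same argument applies with $\varpi(r)=r^\beta$.

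(2) Lemma \ref{open}, applied to a constant sequence, shows that $\EE$ is closed and gives the local finiteness. Suppose that $\HH^{n-1}(\EE\cap S)>0$ for a $C^1$ hypersurface $S$. Let $U$ be a blow-up at a point $x_0\in\EE\cap S$ of density one in $S$. Then $U$ vanishes on a hyperplane, say $\{x_n=0\}$, and $|DU|\le C|x_n|$ by (P1).

Let $\xi\perp e_n$, and suppose that $a=\sup_{\{x_n>0\}}\xi\cdot DU/x_n$ is positive. Take a maximizing sequence $(y_k',t_k)$, and let $\bar U$ be a limit of $U_{(y_k',0),t_k}$. Then $(\xi\cdot D\bar U)^+\le ax_n$ in $\{x_n>0\}$, with equality at $e_n$. By the strong maximum principle, $\xi\cdot D\bar U\equiv ax_n$ there, which contradicts $\bar U\ge0$. Arguing in the same way for $-\xi$ and in $\{x_n<0\}$, we see that $U$ depends only on $x_n$. Since $0\in\Gamma(U)$, the blow-up of $U$ at $0$ is a half-space solution or a polynomial $p_P$. It is also a blow-up of $u$ at $x_0$, contradicting $x_0\in\EE$.
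\end{proof}

\section{Concave Operators}\label{sec:concave}

In this section $F$ is concave, and we return to the original coordinates.

\begin{proof}[Proof of Theorem \ref{ThmC}(1)]
If the estimate fails, there are solutions $u_k$ in $B_1$ with $0\in\EE(u_k)$ and $|Z(u_k)|\to0$. A subsequence converges to a solution $U$ with $0\in\Gamma(U)$. Let $F(D^2h_k)=1$ in $B_{1/2}$ with $h_k=u_k$ on $\partial B_{1/2}$. The Alexandrov--Bakelman--Pucci estimate gives $0\le u_k-h_k\le C|Z(u_k)|^{1/n}$. So $F(D^2U)=1$ in $B_{1/2}$, and $U\in C^2(B_{1/2})$ by the Evans--Krylov theorem. Thus $0$ is a singular point of $U$, which contradicts Lemma \ref{open}. The second assertion follows, because $Z(u)$ has density $1/2$ at regular points and $0$ at singular points.
\end{proof}

This proof applies to every $F$ for which viscosity solutions of $F(D^2h)=1$ are $C^2$. From now on we assume in addition that $F$ depends only on the eigenvalues. We show that entire solutions have mean convex level sets.

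\begin{lem}\label{meanconvex}
Let $U$ be a solution in $\RR^n$ with $\Gamma(U)\ne\emptyset$. Then $U\in C^{1,1}$, and $U_{\nu\nu}\le\Delta U$ in $\{U>0\}$ for every unit vector $\nu$.
\end{lem}
\begin{proof}
By (P1) and the Evans--Krylov estimate, $|D^2U|\le C$ in $\{U>0\}$, and $U\in C^{1,1}$. Let $a>0$ be the supremum in $\{U>0\}$ of the largest eigenvalue of $D^2U$. We claim that $F(a\,e_1\otimes e_1)\le1$.

Take a maximizing sequence $x_k$, let $d_k=\dist(x_k,Z(U))$, and let $\bar U$ be a limit of $U_{x_k,d_k}$. The convergence is locally $C^2$ in $B_1\cup\{\bar U>0\}$. In this set $F(D^2\bar U)=1$ and $D^2\bar U\le aI$. After a rotation, $\bar U_{11}(0)=a$. By concavity, $\bar U_{11}$ is a Pucci subsolution in the same set \cite[Chapter 5]{CC}. So $\bar U_{11}\equiv a$ in $B_1$, and then in a component $O$ of $\{\bar U>0\}$.

Since $D^2\bar U\le aI$, it follows that $D\bar U_1=ae_1$ in $O$. Thus $\bar U_1=a(x_1-t)$ in $O$ for some $t$, and $\partial O\subset\{x_1=t\}$. So $O$ contains an open half-space bounded by $\{x_1=t\}$. There
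\[
\bar U=\tfrac a2(x_1-t)^2+\psi(x_2,\dots,x_n),\qquad0\le\psi\in C^2(\RR^{n-1}).
\]
At a minimum point of $\psi+\eps|\cdot|^2$ we obtain $1\ge F(a\,e_1\otimes e_1)-C\eps$. This proves the claim.

Now let $M=D^2U(x)$ with $U(x)>0$. Average $QMQ^T$ over the orthogonal matrices $Q$ that fix $\nu$. By concavity, rotation invariance and the claim,
\[
F\Big(U_{\nu\nu}\,\nu\otimes\nu+\frac{\Delta U-U_{\nu\nu}}{n-1}(I-\nu\otimes\nu)\Big)\ge F(M)=1\ge F(U_{\nu\nu}\,\nu\otimes\nu).
\]
Ellipticity gives $\Delta U\ge U_{\nu\nu}$.
\end{proof}

\begin{lem}\label{null}
If $U$ is a solution in $\RR^n$, then $\HH^{n-1}(\EE(U))=0$.
\end{lem}
\begin{proof}
We may assume $\Gamma(U)\ne\emptyset$. We use the classical perimeter bound for mean convex foliations. Let $X=DU/(\tau^2+|DU|^2)^{1/2}$. By Lemma \ref{meanconvex}, $X$ is Lipschitz and
\[
\operatorname{div}X=\frac{\Delta U-D^2U\,X\cdot X}{(\tau^2+|DU|^2)^{1/2}}\ge0\quad\text{a.e.}
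\]
Let $\phi_t=\min\{U/t,1\}$ and $0\le\zeta\in C_c^1(\RR^n)$. Integration by parts gives $\int\zeta\,X\cdot D\phi_t\le\int|D\zeta|$. Letting $\tau\to0$, we get $\int\zeta|D\phi_t|\le\int|D\zeta|$. Letting $t\to0$, we find that $\{U>0\}$ has locally finite perimeter.

By (P2) and Theorem \ref{ThmC}(1), $\EE(U)$ lies in the measure theoretic boundary of $\{U>0\}$. By the theorems of De Giorgi and Federer \cite[Chapter 5]{EG}, this boundary is covered by countably many $C^1$ hypersurfaces and an $\HH^{n-1}$-null set. Theorem \ref{ThmB}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}(2)]
We claim that there is $K\ge2$ with the following property. If $u$ is a solution in $B_K$ with $0\in\Gamma$, then $\Gamma\cap\overline{B_1}$ is covered by a set $G\subset\Gamma\setminus\EE$ and finitely many balls $B_{r_i}(x_i)$, where
\[
\HH^{n-1}(G)\le K,\qquad x_i\in\Gamma\cap\overline{B_1},\qquad r_i\le\tfrac14,\qquad\sum_ir_i^{\,n-1-1/K}\le\tfrac12 .
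\]
Suppose that this fails for $u_k$ with $K=k$, and let $U$ be a subsequential limit. By Lemma \ref{null}, the compact set $\EE(U)\cap\overline{B_1}$ is covered by finitely many open balls of radii $r_i/2$, with $r_i\le1/4$ and $\sum_ir_i^{n-1}\le1/4$. We cover the rest of $\Gamma(U)\cap\overline{B_1}$ by finitely many balls from Lemma \ref{open}. For large $k$, the two families cover $\Gamma(u_k)\cap\overline{B_1}$. We replace each ball of the first family that meets this set by a ball of radius $r_i$ centered on the set, and discard the others. This gives an admissible cover for large $k$, a contradiction.

Since $B_{Kr_i}(x_i)\subset B_K$, the claim can be iterated. The balls of generation $j$ satisfy $\sum r^{n-1-1/K}\le2^{-j}$. The sets $G$ of all generations therefore have total measure at most $2K$. The remainder of $\Gamma\cap\overline{B_1}$ contains $\EE\cap\overline{B_1}$ and is covered by the balls of every generation, so its $\HH^{n-1-1/K}$ measure is zero. The theorem follows by scaling and covering.
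\end{proof}

\end{document}
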